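\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\F{\mathbb F}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cS{\mathcal S}\def\cA{\mathcal A}
\def\cW{\mathcal W}\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\Mp{\mathrm{Mp}}
\def\len{\operatorname{len}}\def\Hom{\operatorname{Hom}}\def\Sym{\operatorname{Sym}}
\def\La{L^{\mathrm{alg}}}

\begin{document}

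\title{The Bloch--Kato conjecture for non-central periods of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ono, Rolen and Sprung interpreted the zeta-polynomial of a newform $f\in S_k(\Gamma_0(N))$ in terms of Shafarevich--Tate groups by assuming the Bloch--Kato conjecture. We prove the $p$-part of that conjecture for $L(f,j)$ when $2\le j\le k-2$ and $j\ne k/2$. The prime $p>2k$ may be ordinary or non-ordinary. It must have large residual image and avoid a finite set depending only on $N$ and $|j-k/2|$, which in level one is empty under Vandiver's conjecture. For square $N$ and ordinary $p$ there is one further condition. We deduce Kato's main conjecture on the corresponding branches, none of which is self-dual. The proof uses congruences on definite orthogonal groups, and rests on an integral solution of the basis problem for theta series of half-integral weight.
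\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $f=\sum a_tq^t\in S_k(\Gamma_0(N))$ be a normalized newform of even weight, and let $\epsilon(f)$ be the sign in the functional equation of $\Lambda(f,s)=(\sqrt N/2\pi)^s\Gamma(s)L(f,s)$. In response to a question of Manin, Ono, Rolen and Sprung \cite{ORS} attached to $f$ a polynomial $Z_f(s)$ whose zeros lie on $\mathrm{Re}(s)=1/2$. It is determined by
\begin{equation}\label{Z}
\sum_{i\ge0}Z_f(-i)z^i=(1-z)^{1-k}\sum_{j=1}^{k-1}\binom{k-2}{j-1}\Lambda(f,j)z^{k-1-j}.
\end{equation}
They asked for the arithmetic meaning of the numbers $Z_f(-i)$, and gave an answer conditional on the Bloch--Kato conjecture \cite{BK} for the values $L(f,j)$. We prove this conjecture, under explicit hypotheses on the prime, for every term of \eqref{Z} except the middle one and the two outer ones.

Let $\lambda\mid p$ be a prime of $\Q(f)$, with valuation $v$ and completed ring of integers $\cO$. Let $T$ be a stable lattice in Deligne's $\lambda$-adic representation, on which geometric Frobenius at $r$ has trace $a_r$. Put $\overline T=T/\lambda T$ and $W=T\otimes\Q_p/\Z_p$. We write $\Sha_f(j)$ for the quotient of the Selmer group $H^1_{\mathbf f}(\Q,W(j))$ by its divisible part, and $\len$ for length over $\cO$. Let $\Omega^\pm$ be the canonical periods: dividing the $\pm$ parts of the Eichler--Shimura cocycle of $f$ by them gives primitive classes in $H^1(\Gamma_1(N),\Sym^{k-2}\cO^2)$. The signs are labeled so that
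\[
\La(f,j):=\frac{(j-1)!\,L(f,j)}{(2\pi i)^j\,\Omega^{(-1)^j}}\in\Q(f).
\]

Given $n\ge1$, we call $\lambda$ \emph{$n$-admissible} if
\begin{enumerate}
\item[(A1)] $p>2k$ and $p\nmid N$;
\item[(A2)] the image of Galois in $\GL(\overline T)$ contains a conjugate of $\SL_2(\F_p)$;
\item[(A3)] every prime dividing $N$ has order greater than $4n+2$ in $\F_p^\times$.
\end{enumerate}
If $f$ has no CM, then all but finitely many $\lambda$ are $n$-admissible. For such $\lambda$ and $|j-k/2|=n$, the groups of global points and the Tamagawa factors are trivial (see Lemma~\ref{aux} and \cite[Theorem 4.1]{BK}). The $\lambda$-part of the Bloch--Kato conjecture is then the equality
\begin{equation}\label{BK}
\len\Sha_f(j)=v\big(\La(f,j)\big).
\end{equation}
Finally, let $\delta_n:=\prod_{i=1}^{n-1}\#K_{4i}(\Z)$.

\begin{theorem}\label{Thm1}
Let $2\le j\le k-2$ with $n:=|j-k/2|\ge1$. Let $\lambda$ be $n$-admissible with $p\nmid\delta_n$. Then \eqref{BK} is true in each of the following cases:
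\begin{enumerate}
\item[(a)] $N$ is not a square;
\item[(b)] $\epsilon(f)=(-1)^{n+1}$;
\item[(c)] $f$ is non-ordinary at $\lambda$, or more generally $\overline T|_{G_{\Q_p}}$ is not a direct sum of two characters.
\end{enumerate}
\end{theorem}

\begin{remark}
We have $\delta_1=\delta_2=\delta_3=1$ \cite{Ro,DEKM}. If $p$ satisfies Vandiver's conjecture, as every $p<2^{31}$ does \cite{HHO}, then $p\nmid\delta_n$ for all $n$ \cite{Kh}. In level one, (A3) is vacuous and (b) says that $j$ is odd.
\end{remark}

By \eqref{Z}, the theorem says that the values of the zeta-polynomial measure Shafarevich--Tate groups through their finite differences:
\begin{equation}\label{diff}
\len\Sha_f(j)=v\bigg(\frac1{\Omega^{(-1)^j}}\sum_{i=0}^{k-1-j}(-1)^i\binom{k-1}{i}Z_f(i+j+1-k)\bigg).
\end{equation}

Our second result is Kato's main conjecture \cite[Conjecture 12.10]{Ka} on the branch through $j$. Let $\mathbf H^1$ and $\mathbf H^2$ be Kato's Iwasawa cohomology groups of $T(j)$ over the cyclotomic $\Z_p$-extension of $\Q$, and let $\mathbf Z\subset\mathbf H^1$ be the submodule generated by his zeta element.

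\begin{theorem}\label{Thm2}
Under the hypotheses of Theorem~\ref{Thm1}, the Iwasawa modules $\mathbf H^2$ and $\mathbf H^1/\mathbf Z$ have the same characteristic ideal.
\end{theorem}

Both theorems are deduced from the following one, which has no hypothesis on $K$-groups.

\begin{theorem}\label{Thm3}
Let $j$ and $n$ be as in Theorem~\ref{Thm1}, let $\lambda$ be $n$-admissible, and assume {\rm(a)} or {\rm(b)}. Then
\[
v\big(\La(f,j)\big)-v(\delta_n)\le\len\Sha_f(j)\le v\big(\La(f,j)\big).
\]
\end{theorem}

The upper bound is Kato's \cite{Ka}, and our contribution is the lower bound. The lower bounds of Skinner and Urban \cite{SU} at ordinary primes, and of Castella, Liu and Wan \cite{CLW} at non-ordinary primes, concern the self-dual branch of the Iwasawa algebra. When $p>k$, the only critical point on that branch is $k/2$. In weight $k>2$ these theorems also need a prime exactly dividing $N$. Away from the center, Brown \cite{Br} used Saito--Kurokawa lifts to obtain nonzero Selmer classes for $n=1$, assuming that some auxiliary $L$-values are units. Related congruences appear in Harder's conjecture (see \cite{vdG}), in Katsurada's work on Ikeda lifts \cite{Ks}, and in the work of Chenevier and Lannes on definite orthogonal groups \cite{CL}. We know of no earlier general proof of \eqref{BK} at a non-central point for forms without CM.

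We follow the strategy of Ribet \cite{Ri}. The form $f$ has a theta lift to a definite orthogonal group in $2n+3$ variables, with Galois representation a twist of $T$ plus $2n$ consecutive powers of the cyclotomic character. The norm of this lift is essentially $L(f,k/2+n)\zeta(-1)\zeta(-3)\cdots\zeta(1-2n)$. To extract congruences from the norm, one must know that the theta correspondence loses nothing modulo $p$. This is our main new ingredient (Theorem~\ref{basis}). Over $\C$, such spanning theorems are deduced from the nonvanishing of the $L$-value, as in \cite{Wa1}. That argument fails at exactly the primes of interest, so we give a geometric one. The congruences yield extensions of one extreme character by the other constituents. Extensions by characters account for the zeta values and for $\delta_n$, and the rest lie in $\Sha_f$.

\begin{remark}
We prove nothing at $j=1$, $k/2$, $k-1$ or at inadmissible primes, so we do not make all of \cite[Theorem 1.4]{ORS} unconditional. We use Shin's weak transfer for classical groups \cite{Sn}. Its one hypothesis, the weighted fundamental lemma, is proved in the recent preprint \cite{HD}.
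\end{remark}

In Section~\ref{Theta} we solve the integral basis problem. In Section~\ref{Inner} we compute two Petersson products. Section~\ref{Proofs} contains the proofs of Theorems~\ref{Thm1}, \ref{Thm2} and \ref{Thm3}, and Section~\ref{Ex} gives two examples.

\section{Theta series with integral coefficients}\label{Theta}

Both sides of \eqref{BK} are invariant under $j\mapsto k-j$, by Flach's duality \cite{Fl} and the functional equation. So we fix an $n$-admissible $\lambda$ and put
\[
j=\tfrac k2+n,\qquad j'=k-j,\qquad\nu=j'-1\ge1,\qquad m=2n+3,\qquad\kappa=\tfrac{k+1}2=\tfrac m2+\nu.
\]
We fix an isomorphism $\C\cong\overline\Q_p$ inducing $\lambda$, extend $v$ to $\C$, and let $R\subset\C$ be the valuation ring. The words \emph{integral} and \emph{unit} refer to $R$. A modular form is integral if its Fourier coefficients are. All levels are prime to $p$. By the $q$-expansion principle, the integral forms of a given weight on $\Gamma(M)$ make up a lattice stable under $\Mp_2(\Z)$.

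\subsection{A quadratic space}

\begin{lemma}\label{aux}
There are primes $\ell\equiv7$ and $\ell'\equiv1\pmod 8$, not dividing $Np$, with the following property. If $r\in S:=\{\ell,\ell'\}\cup\{r\mid N\}$, then $r$ has order greater than $4n+2$ modulo $p$, and $\overline T(j)|_{G_{\Q_r}}$ has no trivial constituent. For $r\in S$ we have $H^1_{\mathbf f}(\Q_r,W(j'))=H^1(\Q_r,W(j'))$, and the Tamagawa factors of $T(j)$ and $T(j')$ at $r$ are trivial.
\end{lemma}

\begin{proof}
The group $\SL_2(\F_p)$ is perfect, and the trace is nonconstant on each of its cosets. Chebotarev's theorem therefore gives suitable $\ell$ and $\ell'$ which are primitive roots modulo $p$. If $r\,\|\,N$, then the Frobenius eigenvalues on $T(j)$ are $\pm r^{-n}$ and $\pm r^{-n-1}$, which are not $1$ modulo $\lambda$. If $r^2\mid N$, then inertia acts on the semisimplified local representation through a finite group with no fixed vector, because $f$ has trivial character. The order of this group is prime to $p$, since $p\nmid6r(r^2-1)$. So there is no unramified constituent modulo $\lambda$.

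It follows that $H^1_{\mathbf f}(\Q_r,T(j))=0$, and local duality gives the statement about $W(j')$. The Tamagawa factor of $T(i)$ equals both $[H^1_{\mathbf f}(T(i)):H^1_{\rm ur}(T(i))]$ and $[H^1_{\rm ur}(W(i)):H^1_{\mathbf f}(W(i))]$. The first index is $1$ for $i=j$, and the second is $1$ for $i=j'$.
\end{proof}

Write $\langle c\rangle$ for the quadratic form $cx^2$. Let $D$ be the quaternion algebra ramified at $\ell'$ and $\infty$, with its norm form and a maximal order $\cO_D$. We define positive definite spaces and lattices by
\[
V'=\langle\ell'\rangle\perp\langle1,\ell\rangle^{n-1},\quad L'=\Z\perp\cO_{\Q(\sqrt{-\ell})}^{\,n-1},\qquad V=V'\perp D,\quad L=L'\perp\cO_D.
\]
Then $(V,Q)$ has dimension $m$ and signed discriminant $d_V=\ell'(-\ell)^{n-1}$. Let $G=\mathrm O(V)$. For $r\notin S$ the group $\mathrm{SO}(L_r)$ is hyperspecial, and $L_r^\vee/L_r$ is trivial unless $r=2$, when it has order $2$.

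Let $\cH$ be the space of harmonic polynomials of degree $\nu$ on $V$, with the integral structure given by $L$. For $P\in\cH$ and a Schwartz function $\phi$ on $V(\A_f)$, the series
\[
\theta(\phi,P):=\sum_{w\in V}\phi(w)P(w)q^{Q(w)}
\]
is a cusp form of weight $\kappa$. We call $\phi=\prod\phi_r$ \emph{basic} if each $\phi_r$ is $R$-valued, and $\phi_r$ is the characteristic function of a coset of $L_r$ in $L_r^\vee$ for each $r\notin S$.

We regard modular forms as functions on $\Mp_2(\A)$. The formation of theta series is then equivariant for the Weil representation, which preserves $R$-valued functions away from $p$. Let $\cS$ be the space of cusp forms of weight $\kappa$ on the groups $\Gamma(M)$ with $M$ supported on $S\cup\{2,3\}$. The groups $\SL_2(\Z/M)$ have order prime to $p$, so averaging over them or their double covers preserves integrality.

Put $\Sigma=\{\ell'\}\cup(\{2,3\}\setminus S)$, and let $K$ be the metaplectic cover of $\prod_{r\in\Sigma}\SL_2(\Z_r)$. Let $\cW$ be its Weil representation on functions on $\prod_{r\in\Sigma}L_r'^\vee/L_r'$. Let $\cC$ be the sum of the cuspidal irreducible representations of $\SL_2(\F_{\ell'})$. We define $\cS^\circ\subset\cS$ to be the sum of the images of all $K$-maps $\cW\otimes\cC\to\cS$.

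\begin{theorem}\label{basis}
Every integral form in $\cS^\circ$ is a finite sum of series $\theta(h\phi,P)$, where $\phi$ is basic, $P$ is integral, and $h\in G(\A_f)$ has $h_p=1$.
\end{theorem}

The proof does not involve $f$, so the theorem also holds for the complex conjugate ring $\overline R$.

\subsection{Division by unary theta series}

\begin{lemma}\label{divide}
Let $A$ be even and prime to $p\ell$, let $4\mid M_0$, and let $B>AM_0$ be a power of $\ell$ with $p\nmid B-A$. For $\alpha\bmod A$ and $\beta\bmod B$ put
\[
\theta_{\alpha\beta}=\sum_{x\equiv\alpha\,(A),\ x\equiv\beta\,(B)}q^{x^2/2AB}.
\]
Let $g_\alpha$ be any integral cusp forms of weight $\kappa_0\ge7/2$ on $\Gamma(M_0)$. Then there are integral cusp forms $h_\beta$ of weight $\kappa_0-1/2$, with level supported on the primes dividing $6ABM_0$, such that $g_\alpha=\sum_\beta\theta_{\alpha\beta}h_\beta$ for all $\alpha$.
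\end{lemma}

\begin{proof}
Let $M$ be a large power of $6ABM_0$, and let $X$ be the connected modular curve $X(M)$ over $\Z_p[\mu_M]$, with cuspidal divisor $C$. Dividing by $\eta^{2w}$ identifies forms of weight $w\in\frac12\Z$ with sections of $\omega^w:=\cO_X(\frac{wM}{12}C)$. The canonical bundle is $\omega^2(-C)$. Let $\cK$ and $\mathcal F$ be the kernel and image of
\[
\Theta=(\theta_{\alpha\beta}):\cO_X^B\longrightarrow(\omega^{1/2})^A.
\]

\emph{The image at the cusps.} Take representatives $-A/2<\alpha\le A/2$. Row $\alpha$ of $\Theta$ is divisible by $q^{\alpha^2/2AB}$. After this division, the columns with $-A/2<\beta\le A/2$ form a matrix whose constant term is the identity. So at $\infty$ the sheaf $\mathcal F$ is freely generated by the vectors $q^{\alpha^2/2AB}e_\alpha$. Since $\alpha^2/2AB<1/M_0$, the vector $(g_\alpha)$ is there a section of $\mathcal F\otimes\omega^{\kappa_0-1/2}(-C)$. The same holds at every cusp. Indeed, the Weil representation for $\Z/AB$ is a tensor product, so $\Mp_2(\Z)$ multiplies $\Theta$ on each side by constant invertible matrices.

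\emph{The image away from the cusps.} Put $\mathsf q=q^{1/A}$. The series $\vartheta_\beta(z)=\sum_{x\equiv\beta\,(B)}\mathsf q^{x^2/2B}z^x$ are a basis of the sections of a line bundle of degree $B$ on $\C^\times/\mathsf q^\Z$. For $z\in\mu_A$ we have $\vartheta_\beta(z)=\sum_\alpha z^\alpha\theta_{\alpha\beta}$. Thus $\Theta$ is, up to a constant invertible matrix, evaluation on $\mu_A$.

Fix $z_0\in\mu_A$. Choose a divisor in this linear system consisting of the other points of $\mu_A$ and $B-A+1$ torsion points outside $\mu_A$, of order prime to $p$. The corresponding section is a product of $B$ Jacobi theta functions with characteristics. Multiplying out writes it as $\sum u_\beta\vartheta_\beta$, where the $u_\beta$ are integral theta series of level prime to $p$. It vanishes on $\mu_A\setminus\{z_0\}$. By the triple product formula, its value at $z_0$ has no zeros in the upper half-plane and has an integral inverse. Hence $\Theta$ is surjective on a finite cover of $X\setminus C$, and so on $X\setminus C$ itself.

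Therefore $\mathcal F$ and $\cK$ are vector bundles, $\cK$ has rank $B-A$, and $(g_\alpha)$ is a global section of $\mathcal F\otimes\omega^{\kappa_0-1/2}(-C)$ over $R$.

\emph{The kernel.} For $c=1,\dots,B-A$ consider
\[
\Xi(z)=\sum_{i\in\Z}(-1)^i\mathsf q^{A(i+1/2)^2/2}z^{A(i+1/2)},\qquad
\vartheta'_c(z)=\sum_{i\in\Z}(-1)^i\mathsf q^{(c+(B-A)i)^2/2(B-A)}z^{c+(B-A)i}.
\]
The function $\Xi$ vanishes on $\mu_A$. The identity
\[
\frac{x^2}{A}+\frac{y^2}{B-A}=\frac{(x+y)^2}{B}+\frac{((B-A)x-Ay)^2}{AB(B-A)}
\]
gives $\Xi\vartheta'_c=\sum_\beta u_{c\beta}\vartheta_\beta$, where the $u_{c\beta}$ are integral theta series of weight $1/2$ and level prime to $p$. The products $\Xi\vartheta_c'$ are linearly independent over the Laurent series in characteristic $p$, since the $\vartheta'_c$ involve disjoint sets of powers of $z$. So on a finite cover of the special fiber of $X$ there is a generically surjective map $(\omega^{-1/2})^{B-A}\to\cK$.

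On the special fiber, $H^1(\cK\otimes\omega^{\kappa_0-1/2}(-C))$ is dual to $\Hom(\cK,\omega^{5/2-\kappa_0})$. A nonzero element of the latter would give a nonzero section of $\omega^{3-\kappa_0}$ on the cover, but this bundle has negative degree. Hence this $H^1$ vanishes, also over $R$, and $(g_\alpha)$ lifts to $H^0(\omega^{\kappa_0-1/2}(-C))^B$.
\end{proof}

\subsection{Quaternary theta series}

The next lemma is an integral form of Eichler's basis theorem. We prove it with the vanishing cycles of Deligne and Carayol.

\begin{lemma}\label{eichler}
Let $M\ge4$ be supported on $S\setminus\{\ell'\}$. Let $h$ be an integral cusp form of weight $\nu+2$ on $\Gamma(\ell'M)$ which generates a sum of cuspidal representations of $\SL_2(\F_{\ell'})$. Then $h$ is a sum of theta series of $D$ with integral harmonic polynomials of degree $\nu$ and $R$-valued Schwartz functions. These can be taken to be characteristic functions of self-dual lattices at all $r\nmid\ell'M$, the lattice at $p$ being $\cO_D\otimes\Z_p$.
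\end{lemma}

\begin{proof}
It suffices to find such a sum congruent to $h$ modulo the maximal ideal of $R$. We can then project the sum, by averaging, into the module of all forms satisfying the hypothesis, and apply Nakayama's lemma.

Write $h(M\tau)=\sum c(t)q^{t/\ell'}$. Cuspidality at $\ell'$ gives $c(t)=0$ when $\ell'\mid t$. Extend this form by zero to the curve $X$ which classifies elliptic curves with a point of order $M^2$ and a full level $\ell'$ structure. Let $H$ be the part of $H^1_{\rm par}(X,\Sym^\nu\overline\F_p^{\,2})$ on which $\SL_2(\F_{\ell'})$ acts by cuspidal representations. Since $\nu+2<p$, the Fontaine--Laffaille module of this cohomology contains the corresponding cusp forms modulo $p$, compatibly with Hecke operators (\cite{FJ}, \cite[\S1]{DFG}). So every linear relation among the operators $T_t$ on $H$, with $(t,p\ell')=1$, holds on those forms. For $t$ in a fixed class $t_0$ modulo $\ell'$, the coefficient $c(t)$ is the value of a fixed linear functional on the image of $h(M\tau)$ under $T_t$. Hence there is a linear functional $\xi$ on $\mathrm{End}(H)$ with $c(t)\equiv\xi(T_t)$ for all such $t$ prime to $p$.

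Now compute $H$ by nearby cycles in characteristic $\ell'$, as in \cite[\S4]{Ca}. Over an ordinary point or a cusp, the stalks add up to representations induced from a Borel subgroup and trivial on its unipotent radical. These have no cuspidal part. Therefore
\[
H=\bigoplus_E\Psi_E\otimes\Sym^\nu H^1(E,\overline\F_p),
\]
where $E$ runs over the supersingular curves with a point of order $M^2$, and $\Psi_E$ is the cuspidal part of the vanishing cycles at $E$. The $(E,E')$ block of $T_t$ is $\sum_\gamma\gamma^*\otimes\Sym^\nu\gamma^*$, summed over the isogenies $\gamma:E\to E'$ of degree $t$ which respect the marked points. The action of $\gamma$ on vanishing cycles depends only on $\gamma$ modulo a fixed power of $\ell'$ \cite{Be}. The matrix coefficients of $\Sym^\nu$ are harmonic for the determinant.

So $\xi(T_t)$ is the reduction of the $t$-th coefficient of a sum of theta series of the lattices $(\Hom(E,E'),\deg)$, with congruence conditions at the primes dividing $\ell'M$. We include $\deg\gamma\equiv t_0\pmod{\ell'}$ among these conditions and sum over $t_0$. With the form $\deg/\ell'M$, these lattices are self-dual away from $\ell'M$ and span spaces isometric to $D$. Weak approximation gives the stated lattice at $p$.

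The resulting sum agrees with $h$ in characteristic $p$ at all exponents prime to $p$. The difference is killed by $q\frac{d}{dq}$ and has weight strictly between $0$ and $p-1$, so it is zero \cite{Kz}.
\end{proof}

\subsection{Proof of Theorem~\ref{basis}}

Since $K$ acts through groups of order prime to $p$, we may assume that the given form is $\mathbf g(\phi\otimes u)$. Here $\mathbf g:\cW\otimes\cC\to\cS$ is a $K$-map defined over $R$, and $\phi$ and $u$ are integral.

Let $L''=\Z\perp\Z[\sqrt{-\ell}]^{n-1}\subset L'$, an orthogonal sum of $m-4$ lines. Then $\cW$ is an $R$-direct summand of the module of functions on the prime-to-$\ell$ part of $L''^\vee/L''$. (If $2\in S$, tensor with a fixed characteristic function at $2$.) Extend $\mathbf g(\cdot\otimes u)$ linearly to this module. For a line $\langle c\rangle$, the theta series of the cosets of $\ell^e\Z$ in its dual are the series $\theta_{\alpha\beta}$ with $AB=2c\ell^{2e}$. As $\ell^2\not\equiv1\pmod p$, there are arbitrarily large $e$ with $p\nmid B-A$.

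We apply Lemma~\ref{divide} to the lines one at a time. The last application is in weight $\nu+5/2\ge7/2$. We obtain $R$-valued Schwartz functions $\phi_\beta$ on $V'(\Q_\ell)$ and integral cusp forms $h_\beta(u)$ of weight $\nu+2$, linear in $u$, such that
\[
\mathbf g(\phi\otimes u)=\sum_\beta\theta_{V'}(\phi\otimes\phi_\beta)\,h_\beta(u)\qquad\text{for all }\phi\in\cW,\ u\in\cC.
\]
Since $\ell\notin\Sigma$, this identity persists when we replace $h_\beta(u)$ by the average of $\gamma h_\beta(\gamma^{-1}u)$ over $\gamma\in K$. The new forms satisfy the hypothesis of Lemma~\ref{eichler}, so they are sums of theta series of $D$. Self-dual lattices in $D\otimes\Q_r$ form a single orbit under the orthogonal group, so the products have the required shape. \qed

\section{Two Petersson products}\label{Inner}

We normalize the Petersson product $\langle\ ,\ \rangle$ by dividing by the index of the group. Put $\Omega=\Omega^{(-1)^j}$, and let $\Pi_f$ be the automorphic representation of $\mathrm{PGL}_2$ generated by $f$.

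\subsection{A product equal to the period}

The following argument adapts one of Ash and Stevens \cite{AS}.

\begin{lemma}\label{twist}
Let $M$ be a multiple of $N$ prime to $p$, and let $F=\sum_{(t,M)=1}a_tq^t$. There is a primitive character $\chi$ of conductor prime to $Mp$, with $\chi(-1)=(-1)^{j+1}$, such that $L(F,\chi,k-1)/\pi^{k-1}\Omega$ is a unit.
\end{lemma}

\begin{proof}
Let $N'$ be the level of $F$. Since $\overline T$ is irreducible, the relevant half of the modular symbol of $F$ is integral after division by $\Omega$. By Ihara's lemma \cite[Proposition 1.4]{DFG}, its class in $H^1(\Gamma_1(N'),\Sym^{k-2}\overline\F_p^{\,2})$ is nonzero. Let $c(\gamma)$ be the reduction of this symbol on the path from $0$ to $\gamma0$. Let $\varphi(b/d)$ be its reduction on the path from $b/d$ to $\infty$, evaluated at the polynomial $(d\tau-b)^{k-2}$.

Suppose that the lemma is false. Then $\varphi(0)=0$. For a prime $r\equiv-1\pmod{N'p}$, the sums $\sum_b\overline\chi(b)\varphi(b/r)$ are reductions of integral multiples of the numbers in the lemma. As $p\nmid r-1$, we get $\varphi(b/r)=0$ for all $b$ prime to $r$.

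On $\Gamma(N'p)$ the cocycle $c$ is a homomorphism which kills the stabilizer of $0$. By Dirichlet's theorem, any other element can be multiplied by an element of this stabilizer so that its lower right entry is $-r$, with $r$ as above. Hence $c(\gamma)$ vanishes on the polynomial $1$ for all $\gamma\in\Gamma(N'p)$. The span of these $c(\gamma)$ is stable under $\SL_2(\F_p)$, and $\Sym^{k-2}$ is irreducible, so they are all zero. But $H^1(\SL_2(\F_p),\Sym^{k-2})=0$ since $k-2<p-3$. So the class of $c$ is zero, a contradiction.
\end{proof}

We recall Waldspurger's theorem \cite{Wa2}, using the theta correspondence with ternary spaces of discriminant $d_V$. At each place, $\Pi_f$ has a packet of representations of $\Mp_2$. It consists of $\sigma^+$, coming from the split space, and also $\sigma^-$, coming from the anisotropic space, when $\Pi_f$ is a discrete series there. A product $\bigotimes\sigma_r^{\epsilon_r}$ is cuspidal automorphic if and only if $\prod\epsilon_r=\epsilon(f)$. We say that such a product \emph{belongs to $f$}.

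\begin{proposition}\label{test}
Assume {\rm(a)} or {\rm(b)}. There are $g,h\in\cS^\circ$, with coefficients in $R$ and $\overline R$ respectively, such that $g$ lies in a representation belonging to $f$ and $\langle g,h\rangle/\Omega$ is a unit.
\end{proposition}

\begin{proof}
The holomorphic member of the packet at $\infty$ has sign $\mathrm{sgn}(d_V)=(-1)^{n+1}$. In case (b) we take all finite signs to be $+$. In case (a) some prime divides $N$ to an odd power, so $\Pi_f$ is a discrete series there and we can adjust that sign. Either way, there is a holomorphic $\sigma$ of weight $\kappa$ belonging to $f$.

For $r\in\Sigma$, the component $\sigma_r$ is an irreducible principal series. By Frobenius reciprocity, it shares a $K$-type with $\cW\otimes\cC$ if the integral Borel subgroup acts on some vector of the latter by the inducing character. At $r=2,3$ the characteristic function of $L'_r$ is such a vector. At $\ell'$, tensor the characteristic function of a nonzero coset with a vector of $\cC$ having the opposite unipotent character. This can be done with either central sign, and the translates under the torus then realize every tame genuine character. So $\sigma$ contains a nonzero $g\in\cS^\circ$.

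We choose $g$ primitive, on $\Gamma(M)$ with $M$ a square whose prime factors are $S\cup\{2,3\}$, and an eigenvector of the diagonal torus modulo $M$. Then $g_1(\tau)=g(M\tau)=\sum c(t)q^t$ is a form on $\Gamma_0(M^2)$ with an even character $\psi_0$. Put $\psi=\psi_0\left(\frac{-4}{\cdot}\right)^{k/2}$ and $\chi_V=\left(\frac{d_V}{\cdot}\right)$. For $r\nmid M$, the eigenvalue of $T(r^2)$ on $g_1$ is $\psi\chi_V(r)a_r$.

Some $c(t)$ with $p\nmid t$ is a unit. Otherwise the reduction of $g_1^2$, of weight $k+1<p-1$, would be killed by $q\frac d{dq}$, contrary to \cite{Kz}. By Shimura's relations \cite[Theorem 1.9]{Sh}, we may take $t$ squarefree away from $M$. Let $\chi$ be given by Lemma~\ref{twist} for $Mt$. Put $\chi_1=\chi\overline\psi\chi_V$, an even character modulo $M_1=M^2t\operatorname{cond}(\chi)$. Put $\chi_2=\chi_1\psi\left(\frac t\cdot\right)$, a character modulo $M_2=4tM_1^2$. The same relations give
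\[
L(k/2,\chi_2)\sum_{x\ge1}\frac{\chi_1(x)c(tx^2)}{x^{k-1}}=c(t)L(F,\chi,k-1).
\]
Consider the product of a theta series and an Eisenstein series
\[
h_0=\Big(\sum_{x\in\Z}\overline{\chi_1}(x)q^{tx^2}\Big)\cdot\frac{(k/2-1)!}{(2\pi i)^{k/2}}\sum_{(c,d)\ne(0,0)}\frac{\overline{\chi_2}(d)}{(cM_2\tau+d)^{k/2}}.
\]
Its coefficients are algebraic and, as $k/2<p-1$, integral at every prime above $p$. Unfolding shows that the integral of $g_1\overline{h_0}\,y^{\kappa-2}$ over a fundamental domain for $\Gamma_0(M_2)$ is a unit times
\[
\pi^{-k/2}\,\Gamma(\kappa-1)\pi^{1-\kappa}\,c(t)L(F,\chi,k-1).
\]
Since $\Gamma(\kappa-1)/\sqrt\pi$ is a unit, this is a unit times $\Omega$. To obtain $h$, apply the trace which removes the primes not dividing $M$ from the level, and replace $\tau$ by $\tau/M$. Then project onto the $K$-types of $\cS^\circ$.

It remains to make $h$ cuspidal. On the quotient of the modular forms by the cusp forms, the eigenvalues of $\psi\chi_V(r)^{-1}T(r^2)$ are the Frobenius traces of sums of two characters. As $\overline T$ is irreducible, there is a polynomial in these operators, with coefficients in $\overline R$, which kills this quotient and whose adjoint acts on $g$ by a unit. Applying it to $h$ completes the proof.
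\end{proof}

\subsection{An integral inner product formula}

Let $U=\prod U_r\subset G(\A_f)$, where $U_r=\mathrm O(L_r)$ for $r\notin S$. For $r\in S$ let $U_r$ be an open pro-$r$ subgroup of $\mathrm O(L_r)$ which acts trivially on $L_r^\vee/L_r$ and fixes the finitely many Schwartz functions under consideration. Let $\cM$ be the space of $G(\Q)$-equivariant maps $x:G(\A_f)/U\to\cH$. We represent the classes in $G(\Q)\backslash G(\A_f)/U$ by elements $h$ with $h_p=1$, and call $x$ integral if all the $x(h)$ are. Summing over these representatives, put
\[
\theta_\phi(x)=\sum_h\theta(h\phi,x(h)),\qquad[x,y]=\sum_h[x(h),y(h)],\qquad\text{where }[P,P']=P(\partial)\overline{P'}.
\]
The stabilizers in $G(\Q)$ are trivial, so each series in Theorem~\ref{basis} is $\theta_\phi(x)$ for an integral $x$.

We call an automorphic representation $\Pi$ occurring in $\cM$ \emph{special} if its Satake parameters outside $S$ are
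\begin{equation}\label{special}
c_r(\Pi_{f'})\oplus\operatorname{diag}\big(r^{n-1/2},r^{n-3/2},\dots,r^{1/2-n}\big)
\end{equation}
for a newform $f'$ of weight $k$ and trivial character, unramified outside $S$, with residual representation $\overline T$. Let $\cM^{\rm sp}=\bigoplus_{f'}\cM_{f'}$ be the corresponding subspace of $\cM$, and put
\[
\mathfrak b=\zeta(-1)\zeta(-3)\cdots\zeta(1-2n).
\]

\begin{proposition}\label{rallis}
Suppose that $\phi$ and $\overline{\phi'}$ are basic. There is an endomorphism $\mathsf Z$ of $\cM^{\rm sp}$, preserving each $\cM_{f'}$ and the lattice of integral vectors, such that
\[
\langle\theta_\phi(x),\theta_{\phi'}(y)\rangle=\mathfrak b\,\pi^{-j}L^S(f',j)\,[\mathsf Zx,y]\qquad(x\in\cM_{f'},\ y\in\cM).
\]
\end{proposition}

This is a form of the Rallis inner product formula. What we need to add is the integrality of $\mathsf Z$ for arbitrary data at $S$.

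\begin{proof}
We write $\sim$ for equality up to a unit independent of $x$, $y$ and $f'$.

\emph{Step 1: the Siegel--Weil formula.} Let $\mathbb G$ be the orthogonal group of $\mathbb V=V\perp(-V)$, let $\mathbb P$ be the stabilizer of the diagonal, and let $I(s)$ be the normalized induction of $|\det|^s$ from $\mathbb P$. We define standard sections using $G(\R)\times G(\R)$ and the stabilizer of the unimodular lattice $\{(w,w')\in L^\vee\times L^\vee:w-w'\in L\}$. A Schwartz function $\Phi$ on $\mathbb V(\A)$ gives a standard section $F_\Phi$ whose value at $s=-n$ is
\[
g\longmapsto\int_{V(\A)}\Phi(g^{-1}(w,w))\,dw.
\]
The first term identity \cite[\S\S1, 7]{GQT} says that the Eisenstein series $E(s,F_\Phi)$ is holomorphic at $s=-n$. Its value there is twice the regularized integral of the theta series of $\Phi$ over $\SL_2(\Q)\backslash\SL_2(\A)$, which has volume $1$. On $G\times G$ our theta series are products of cusp forms, so the regularized integral is the ordinary one.

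At $\infty$ we use the functions $Pe^{-2\pi Q}$, for which $\int P\overline{P'}e^{-4\pi Q}\sim\pi^{-\nu}[P,P']$. Since $V$ is anisotropic, $G(\Q)\times1$ acts simply transitively on $\mathbb P(\Q)\backslash\mathbb G(\Q)$. With $F=F_{\phi\otimes\overline{\phi'}}$, unfolding gives
\begin{equation}\label{SW}
\langle\theta_\phi(x),\theta_{\phi'}(y)\rangle\sim\pi^{1-\nu}\mathcal Z(-n,F),\qquad\mathcal Z(s,F):=\sum_{h\in G(\A_f)/U}F(s)(h,1)\,[hx,y],
\end{equation}
where the sum is continued meromorphically from large $\mathrm{Re}(s)$.

For $r\notin S$ the section $F_r$ is an integral multiple of the spherical one. At $r=2$ this is because $\Phi\mapsto F_\Phi$ is invariant under $\SL_2(\Q_2)$, and the average of $\phi_2\otimes\phi'_2$ over $\SL_2(\Z_2)$ is a multiple of the characteristic function of our unimodular lattice. We absorb these multiples into $\mathsf Z$. The spherical section contributes the factor \cite{PSR}
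\[
L_r(s+\tfrac12,\Pi)/b_r(s),\qquad b_r(s):=\prod_{i=1}^{n+1}\zeta_r(2s+2i).
\]
This includes $r=2$, since the section is bi-invariant under $\mathrm O(L_r)$ and is given on the split torus by the same formula for every $r$.

\emph{Step 2: the functional equation.} Let $M_r(s):I_r(s)\to I_r(-s)$ be the intertwining operator, and put $a_r(s)=\prod_{i=1}^{n+1}\zeta_r(2s+1-2i)$. For finite $r$, the operator $M_r/a_r$ is entire and multiplies the spherical section by $1/b_r(s)$ (\cite{PSR}, \cite[\S3]{Ya}). The values $F_{\Phi_r}(-n)$ form an irreducible representation containing the spherical vector \cite[\S5]{GQT}. Since $1/b_r(-n)=0$, this representation is killed by $(M_r/a_r)(-n)$.

Let $r\in S$. The integral defining $M_rF_r$ is a Laurent series in $X=r^{-s-n}$ whose coefficients are $R$-valued standard sections. So $M_rF_r/a_r$ is a Laurent polynomial of the same kind, and it is divisible by $1-X$. The polynomial $1/b_r$ is $1-X$ times a polynomial whose value at $X=1$ is a unit. It follows that
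\[
F_r^*:=(b_r/a_r)M_rF_r
\]
is holomorphic at $s=-n$, and that its value there is an $R$-valued vector of $I_r(n)$.

At $\infty$, the eigenvalue of $M_\infty(s)$ on $\cH\otimes\cH$ is its spherical eigenvalue times the ratio of the gamma factors of $\cH$ and of the trivial representation \cite[Theorem 4]{LR}. This ratio is
\[
\pm\prod_{i=0}^{\nu-1}\frac{n+1-s+i}{n+1+s+i},
\]
which at $s=-n$ is the unit $\pm\binom{2n+\nu}{\nu}$. The spherical eigenvalue is $a_\infty/b_\infty$, up to powers of $2$ and $\det L$ which are units at $s=-n$. Let $\xi$ be the completed zeta function and $\mathbf b(s)=\prod_{i=1}^{n+1}\xi(2s+2i)$. The product of the $a_r(s)$ over all places is $\mathbf b(-s)$. So the functional equation of the Eisenstein series gives
\begin{equation}\label{FE}
\mathcal Z(-n,F)\sim\lim_{s\to n}\frac{b_\infty(s)\prod_{r\in S}b_r(s)}{\mathbf b(-s)}\,L^S(s+\tfrac12,\Pi)\,\Big[\prod_{r\in S}\mathsf Z_r(s)\,x,\ y\Big].
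\end{equation}
Here $\mathsf Z_r(s)=\sum_{h\in G(\Q_r)/U_r}F_r^*(h,1)\,h$, with $F_r^*$ now viewed as a section of $I_r(s)$.

\emph{Step 3: the places in $S$.} We claim that $\mathsf Z_r(s)$ is holomorphic at $s=n$ on $\cM^{\rm sp}$, and that its value preserves integral vectors. We may replace $F_r^*$ by an $R$-valued standard section. Then $\mathsf Z_r(s)$ is a rational function of $r^{-s}$ whose Laurent coefficients are integral Hecke operators. It suffices to show that it has a denominator $\prod(1-\alpha r^{-s-1/2})$ with $\alpha\in R$ and each $1-\alpha r^{-n-1/2}$ a unit, since the numerator is then integral as well.

Suppose that the zeta integrals of holomorphic sections against $\Pi_r$ have a pole at $s_1$. The leading coefficient is a $G\times G$-invariant pairing of $I_r(s_1)$ with $\Pi_r\otimes\Pi_r^\vee$ which kills the sections supported on the open orbit. The other orbits contribute representations induced from the character $|\det|^{s_1+t/2}$ of a Levi factor $\GL_t$ with $t\ge1$ \cite[\S1]{KR}. Hence $|\cdot|^{s_1+1/2}$ lies in the cuspidal support of $\Pi_r$.

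Let $\Pi$ be special. The rightmost pole of $L^S(s,\Pi)$ is at $n+\frac12=\frac m2-1$. By \cite[Theorem 1.1]{GJS} (see also \cite[Proposition 2.7]{BMM}), a twist of $\Pi$ by a sign character therefore has a nonzero theta lift to $\Mp_2$. This lift is cuspidal since $\nu\ge1$, and by \eqref{special} its constituents belong to $f'$. By Kudla's theorem on cuspidal supports \cite{Ku}, an unramified character in the support of $\Pi_r$ either is $|\cdot|^i$ for a half-integer $i$ with $|i|\le n-\frac12$, or lies in the support of $\Pi_{f',r}$. In the first case $\alpha r^{-n-1/2}$ is one of $r^{-1},\dots,r^{-2n}$. In the second it reduces to the Frobenius eigenvalue on an unramified constituent of $\overline T(j)$. Lemma~\ref{aux} now proves the claim.

\emph{Step 4: the constant.} For $s=n+u$ we have
\begin{align*}
L^S(s+\tfrac12,\Pi)&=L^S(f',j+u)\prod_{i=1}^{2n}\zeta^S(i+u),\\
\mathbf b(-s)&=\xi(2-2u)\,\xi(1+2u)\prod_{i=1}^{n-1}\xi(2i+1+2u).
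\end{align*}
The poles at $u=0$ cancel. By Lemma~\ref{aux}, the numbers $b_r(n)$ and the omitted Euler factors of $\zeta$ are units. Moreover $\zeta(2i+1)/\xi(2i+1)\sim\pi^i$, $\zeta(2i)\sim\pi^{2i}\zeta(1-2i)$, $\xi(2)\sim\pi$, and $b_\infty(n)\sim\prod_{i=1}^{n+1}\pi^{-n-i}$. So the scalar in \eqref{FE} tends to a unit times $\pi^{-2n-2}\mathfrak b\,L^S(f',j)$. Since $\nu+2n+1=j$, the proposition follows from \eqref{SW}.
\end{proof}

\section{Proof of Theorems~\ref{Thm1}, \ref{Thm2}, and \ref{Thm3}}\label{Proofs}

Until Section~\ref{last} we assume (a) or (b). Take $g$ and $h$ from Proposition~\ref{test}. By Theorem~\ref{basis} for $R$ and $\overline R$, for small enough $U$ we can write
\begin{equation}\label{gh}
g=\sum_i\theta_{\phi_i}(x_i),\qquad h=\sum_l\theta_{\phi'_l}(y_l),
\end{equation}
with $\phi_i,\overline{\phi'_l}$ basic and $x_i,\overline{y_l}$ integral. We enlarge $\cO$ when necessary, keeping the normalization of $v$ and defining $\len$ as the valuation of the Fitting ideal.

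\subsection{A lower bound for congruences}

Consider the $\cO$-algebra generated on $\cM$ by the spherical Hecke operators outside $S\cup\{2,p\}$. By the unramified theta correspondence \cite{Ra}, eigenforms with different eigensystems have orthogonal theta lifts. Only the system $e_f$ given by \eqref{special} with $f'=f$ can contribute to $g$. Thus $e_f$ occurs in $\cM$, and the $e$-components of the $x_i$ satisfy
\begin{equation}\label{orth}
\sum_i\theta_{\phi_i}(x_i^e)=0\qquad(e\ne e_f).
\end{equation}
Let $\T$ be the local factor of the Hecke algebra through which $e_f$ factors. Let $J\subset\T$ be the annihilator of the orthogonal complement of $\cM^{\rm sp}$, and let $\mathfrak c=e_f(J)\subset\cO$.

\begin{proposition}\label{lower}
We have $v(\mathfrak c)\ge v(\mathfrak b)+v(\La(f,j))$.
\end{proposition}

\begin{proof}
Let $t\in J$, so that $tx_i\in\cM^{\rm sp}$. Let $\mathsf Z_{il}$ be the operator of Proposition~\ref{rallis} for $(\phi_i,\phi_l')$. Then $z_l=\sum_i\mathsf Z_{il}tx_i$ is integral. Every $L^S(f',j)$ is nonzero, because $j>(k+1)/2$. So \eqref{orth} and Proposition~\ref{rallis} show that $[z_l^e,y_l]=0$ for $e\ne e_f$. Hence
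\[
e_f(t)\langle g,h\rangle=\sum_{i,l}\langle\theta_{\phi_i}(tx_i),\theta_{\phi_l'}(y_l)\rangle=\mathfrak b\,\pi^{-j}L^S(f,j)\sum_l[z_l,y_l].
\]
The last sum is integral, the Euler factors at $S$ are units, and $\langle g,h\rangle/\Omega$ is a unit.
\end{proof}

\subsection{Galois representations}

Let $\Pi$ occur in $\cM$. By \cite{Sn,HD}, there is an isobaric sum $\boxplus_i\Pi_i[d_i]$ on $\GL_{2n+2}$ with the same infinitesimal character as $\Pi$ and the same Satake parameters outside $S$. Here the $\Pi_i$ are self-dual and cuspidal, and
\[
\Pi_i[d]=\Pi_i|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\Pi_i|\cdot|^{(1-d)/2}.
\]
By strong multiplicity one, whether $\Pi$ is special depends only on its eigensystem. In particular $\mathfrak c\ne0$.

The infinitesimal character $\{\pm\frac{k-1}2,\pm(n-\frac12),\dots,\pm\frac12\}$ is regular. So the $\Pi_i$ have Galois representations, which are crystalline at $p$ \cite[Theorem 2.1.1]{BGGT}. We obtain a representation $\rho_\Pi$ of dimension $2n+2$, unramified outside $S\cup\{p\}$, whose geometric Frobenius eigenvalues at $r$ are $r^{n-1/2}$ times the Satake parameters. Its Hodge--Tate weights are $j',0,-1,\dots,1-2n,1-j$, where the cyclotomic character has weight $1$. The system $e_f$ corresponds to $T_0\oplus\dots\oplus T_{2n}$, where
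\[
T_i=\cO(-i)\quad(0\le i\le2n-1),\qquad T_{2n}=T(j').
\]
The reductions of the $T_i$ are absolutely irreducible and distinct.

\begin{lemma}\label{line}
Suppose that the eigensystem of $\Pi$ factors through $\T$. If $\rho_\Pi$ contains a character with trivial reduction, then $\Pi$ is special.
\end{lemma}

\begin{proof}
The character is crystalline with weight of absolute value less than $p-1$. So it has weight $0$, and hence finite order. Thus $\Pi$ has a Satake parameter of absolute value $r^{1/2-n}$. By the Jacquet--Shalika bound, the parameters of $\Pi_i$ have absolute value strictly between $r^{-1/2}$ and $r^{1/2}$. So some $d_i\ge2n$.

The reduction of $\rho_\Pi$ has just one constituent of dimension $2$, which therefore cannot come from $\Pi_i[d_i]$. Hence $d_i=2n$ and $\Pi_i$ is a character of order at most $2$. Comparing reductions shows that it is trivial. The remaining summand has dimension $2$ and reduction $\overline T(j')$. So it is cuspidal, with trivial central character and weight $k$.
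\end{proof}

\subsection{An upper bound for congruences}

Let $\mathrm{Sel}_i$ be the group of classes in $H^1(\Q,T_i\otimes\Q_p/\Z_p)$ which are unramified outside $S\cup\{p\}$ and lie in $H^1_{\mathbf f}$ at $p$. The next argument is a variant of the lattice constructions of Urban \cite{Ur} and of Bella\"iche and Chenevier \cite{BC}.

\begin{proposition}\label{upper}
We have $v(\mathfrak c)\le\sum_{i=1}^{2n}\len\mathrm{Sel}_i$.
\end{proposition}

\begin{proof}
We may assume that $\mathfrak c\ne\cO$. Put $\T'=\T/J$, and let $I$ be the kernel of $e_f:\T'\to\cO/\mathfrak c$. The ring $\T'[1/p]$ is a product of fields indexed by non-special eigensystems. Let $\cA$ be the image of $\T'[G_\Q]$ under the product of the corresponding $\rho_\Pi$. The trace on $\cA$ is $\T'$-valued, and modulo $I$ it is the trace of $\bigoplus T_i/\mathfrak c$. By \cite[Theorem 1.4.4 and Proposition 1.5.1]{BC}, in a suitable basis $\cA$ consists of the block matrices whose $(i,l)$ block has entries in a finitely generated $\T'$-module $\cA_{il}\subset\T'[1/p]$. These modules satisfy
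\[
\cA_{ii}=\T',\qquad\cA_{il}\cA_{ls}\subset\cA_{is},\qquad\cA_{il}\cA_{li}\subset I\quad(i\ne l).
\]
For $i\ge1$ consider the finite $\cO/\mathfrak c$-module
\[
\mathcal B_i=\cA_{i0}\Big/\Big(I\cA_{i0}+\sum_{l\ne0,i}\cA_{il}\cA_{l0}\Big).
\]
By \cite[Theorem 1.5.5]{BC}, $\Hom(\mathcal B_i,\cO/\mathfrak c)$ embeds in $\mathrm{Ext}^1_{\cA/I\cA}(\cO/\mathfrak c,T_i/\mathfrak c)$. This group embeds in $H^1(\Q,T_i\otimes\Q_p/\Z_p)$, since the reduction of $T_i$ has no invariants.

A finite $\cA$-module is a quotient of a lattice in a sum of copies of the $\rho_\Pi$. So it is unramified outside $S\cup\{p\}$. It is Fontaine--Laffaille at $p$, because the weights lie in an interval of length $k-1\le p-2$. Fontaine--Laffaille extensions lie in the image of $H^1_{\mathbf f}(\Q_p,T_i)$ \cite[Lemmas 4.4 and 4.5]{BK}. Hence $\len\mathcal B_i\le\len\mathrm{Sel}_i$.

Choose elements $x_\alpha\in\cA_{i(\alpha)0}$, with $i(\alpha)\ge1$, which generate all the $\cA_{i0}$ and whose images decompose the $\mathcal B_i$ into cyclic modules $\cO/c_\alpha$. We allow $c_\alpha=1$. Then
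\[
c_\alpha x_\alpha=\sum_\beta u_{\alpha\beta}x_\beta,
\]
where $u_{\alpha\beta}\in I$ if $i(\alpha)=i(\beta)$, and $u_{\alpha\beta}\in\cA_{i(\alpha)i(\beta)}$ otherwise. Every cyclic product $u_{\alpha_1\alpha_2}\cdots u_{\alpha_t\alpha_1}$ lies in $I$. So $\Delta=\det(c_\alpha\delta_{\alpha\beta}-u_{\alpha\beta})$ lies in $\T'$ and is congruent to $\prod c_\alpha$ modulo $I$. Also $\Delta x_\alpha=0$ for all $\alpha$.

If all the $x_\alpha$ vanished in some factor of $\T'[1/p]$, then the basis vector of index $0$ would span a stable line there, contrary to Lemma~\ref{line}. Hence $\Delta=0$, and so $\prod c_\alpha\in\mathfrak c$.
\end{proof}

\subsection{Theorem of Kato}

By \cite{Mn}, (A2) implies that the Galois image on $T$ contains a conjugate of $\SL_2(\Z_p)$. So the results of \cite{Ka} apply. For $i\in\{j,j'\}$, the group $H^1_{\mathbf f}(\Q,W(i))$ is finite \cite[Theorem 14.2]{Ka}, and so it equals $\Sha_f(i)$. Let $z_i$ be Kato's zeta element for $T(i)$. Then \cite[Theorem 14.5]{Ka} states that
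\[
\mu_i(f):=\len\big(H^1(\Z[1/p],T(i))/\cO z_i\big)-\len H^2(\Z[1/p],T(i))\ge0.
\]
We have $H^2(\Q_p,T(i))=0$, since inertia at $p$ has no invariants on $\overline T(k-i)$ for $2\le i\le k-2$. The Tamagawa factors are trivial, so Poitou--Tate duality gives an exact sequence
\[
0\to\frac{H^1(\Z[1/p],T(i))}{\cO z_i}\to\frac{H^1(\Q_p,T(i))}{H^1_{\mathbf f}+\cO z_i}\to\Sha_f(k-i)^\vee\to H^2(\Z[1/p],T(i))\to0.
\]
By the explicit reciprocity law and Fontaine--Laffaille theory, the second term has length $v(\La(f,k-i))$ \cite[14.16--14.21]{Ka}. Therefore
\begin{equation}\label{Kato}
\mu_j(f)=\mu_{j'}(f)=v(\La(f,j))-\len\Sha_f(j)\ge0.
\end{equation}
This does not use (a) or (b).

\subsection{Proof of Theorem~\ref{Thm3}}

The upper bound is \eqref{Kato}. By Lemma~\ref{aux}, we have $\mathrm{Sel}_{2n}=\Sha_f(j')$. Now let $1\le i\le2n-1$. Classes in $\mathrm{Sel}_i$ are trivial at $p$, since $H^1_{\mathbf f}(\Q_p,\Q_p(-i))=0$. They are trivial at $r\in S$, since $r^i$ and $r^{i+1}$ are not $1$ modulo $p$. By Poitou--Tate duality, $\mathrm{Sel}_i$ is dual to a submodule of
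\[
H^2(\Z[1/p],\cO(i+1))\cong K_{2i}(\Z)\otimes\cO.
\]
For odd $i$ this module has length $v(\zeta(-i))$, by the theorem of Mazur and Wiles \cite{MW}. The even $i$ together contribute at most $v(\delta_n)$. Propositions~\ref{lower} and \ref{upper} now give
\[
v(\mathfrak b)+v(\La(f,j))\le v(\mathfrak c)\le\len\Sha_f(j')+v(\mathfrak b)+v(\delta_n).
\]
Since $\len\Sha_f(j')=\len\Sha_f(j)$, this is the lower bound. \qed

\subsection{Proof of Theorem~\ref{Thm1}}\label{last}

Cases (a) and (b) follow from Theorem~\ref{Thm3}. We reduce case (c) to case (a) by raising the level.

By Dickson's theorem, the Galois image on $\overline T(k/2)$ lies, after conjugation, between $\SL_2(\F)$ and $\overline\F_p^\times\GL_2(\F)$ for a finite field $\F$. A generator of tame inertia at $p$ has as its determinant a primitive root $u$. Because $p>2k$, its trace lies in $\F_p^\times$. So it belongs to $\GL_2(\F)$, and the image contains $\operatorname{diag}(u,1)$. Hence there is a prime $r_0\nmid Np$, a primitive root modulo $p$, with $a_{r_0}\equiv r_0^{k/2-1}(r_0+1)$. By \cite{Di}, $f$ is congruent to a newform $f'$ of weight $k$, trivial character, and level $N'r_0$ with $N'\mid N$. Case (a) applies to $f'$, so $\mu_{j'}(f')=0$.

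In case (c), $\overline T|_{G_{\Q_p}}$ has only scalar endomorphisms. Indeed, it is absolutely irreducible if $f$ is non-ordinary. If $f$ is ordinary, it is a nonsplit extension of two characters, and their ratio is neither trivial nor the cyclotomic character or its inverse, since $1<k-1<p-2$. Under these conditions and (A2), Nakamura \cite[Theorem 1.1]{Na} constructs an Euler system over the universal deformation ring of $\overline T$ unramified outside $Nr_0p$. It specializes to Euler systems for the $j'$-th twists of $f$ and $f'$ which have the same reduction. Their bottom classes are Kato's elements times the Euler factors at $s=j$ of the primes dividing $Nr_0$. These factors are units, as in Lemma~\ref{aux}.

The associated Kolyvagin systems have core rank one. By \cite[\S5.2]{MR}, the index of the bottom class equals the length of the dual Selmer group if and only if the Kolyvagin system has nonzero reduction. Here that Selmer group is dual to $H^2(\Z[1/p],T(j'))$, because $H^2(\Q_p,T(j'))$ and the Tamagawa factors are trivial. So $\mu_{j'}(f')=0$ implies that the common reduction is nonzero, which implies that $\mu_{j'}(f)=0$. The theorem follows from \eqref{Kato}. \qed

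\subsection{Proof of Theorem~\ref{Thm2}}

By \cite[Theorem 12.5]{Ka}, we have $\operatorname{char}(\mathbf H^1/\mathbf Z)=\vartheta\cdot\operatorname{char}(\mathbf H^2)$ for some $\vartheta$ in the Iwasawa algebra. By descent \cite[14.14]{Ka}, the value of $\vartheta$ at the trivial character has valuation $\mu_j(f)$. This is $0$ by Theorem~\ref{Thm1} and \eqref{Kato}. The Iwasawa algebra is local, so $\vartheta$ is a unit. \qed

\section{Examples}\label{Ex}

\subsection{The cusp form of weight $26$ and level one}

Let $f=\Delta E_{14}$ and $p=97$. The representation modulo $97$ has large image, and $97$ is a regular prime. So Theorems~\ref{Thm1} and \ref{Thm2} apply to every odd $j\ne13$ with $3\le j\le23$. The prime $97$ divides $\La(f,21)$; this is one of the instances of Harder's conjecture listed in \cite{vdG}. Therefore $\Sha_f(21)$ and $\Sha_f(5)$ contain elements of order $97$.

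\subsection{Newforms of weight $6$}

Here $n=1$ and $\delta_1=1$. A prime $\lambda$ is $1$-admissible when $p\ge13$, condition (A2) holds, and $p\nmid r(r^4-1)(r^5-1)(r^6-1)$ for each prime $r\mid N$. Suppose that $N$ is not a square, or that $\epsilon(f)=1$, or that $\lambda\mid a_p$. Then \eqref{diff} becomes
\[
\len\Sha_f(2)=\len\Sha_f(4)=v\Big(\frac{Z_f(-1)-5Z_f(0)}{\Omega^+}\Big).
\]

\end{document}
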